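# The irregular Deligne–Simpson problem on curves of every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide when a compact Riemann surface carries an irreducible meromorphic connection with prescribed formal types at finitely many points. The genus, pole orders, ramification, eigenvalues and Jordan blocks are arbitrary. The answer is a root criterion, which includes the one conjectured by Boalch. In positive genus it reduces to the determinant condition, with exactly two families of exceptions, both in genus one. We also solve the corresponding problem for stable wild Higgs bundles with arbitrary weights and residues.

## 1. Introduction

### Earlier work

The Deligne–Simpson problem asks for an irreducible tuple of matrices in given conjugacy classes with product 1. Equivalently, it asks for an irreducible connection on $\mathbb P^1$ with prescribed regular singularities. After work of Simpson [Si2] and Kostov, Crawley-Boevey conjectured a root criterion. Sufficiency was proved in [CBS], and necessity by Crawley-Boevey–Hubery [CBH] and Shu [Sh]; see also [He].

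For irregular singularities the following was known.

* Boalch [Bo] conjectured a root criterion for the wild character varieties attached to supernova graphs.
* The additive analogue, on a trivial bundle, was solved for unramified types [HY, Hi].
* Arinkin [Ar] gave an algorithm for rigid connections on $\mathbb P^1$.
* The case of one isoclinic and one regular singularity is treated in [JY, KW], also for other groups.
* The strongest general result is due to Rains ([R1, §11], [R2, Prop. 18.27]). He encodes equations on $\mathbb P^1$ as sheaves on noncommutative rational surfaces. He proves that irreducible sheaves exist for nef classes in a fundamental chamber satisfying the determinant condition, outside explicit exceptions for which he also discusses nonexistence. In [R1] he leaves positive genus open.

Rains's work overlaps with the genus zero case of Theorem A below. What is new here is the root criterion for all formal types, the solution in positive genus, and the version with arbitrary weights.

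### Results

Let $X$ be a smooth connected projective complex curve of genus $g$, and let $P\subset X$ be finite and nonempty. If $g=0$, add points of trivial formal type so that $|P|$ is odd and at least 3.

Choose a rational local coordinate $z$ at each $x\in P$. An *exponential factor* $I$ at $x$ is a polynomial $q_I\in t^{-1}\mathbb C[t^{-1}]$, where $z=t^{r_I}$ with $r_I$ minimal, taken up to Galois conjugacy. A formal connection of rank $n$ at $x$ is a sum of direct images, under $z=t^{r_I}$, of connections $(d+dq_I)\otimes R_I$ with $R_I$ regular. It is determined by the factors $I$ and the conjugacy classes of the monodromies $A_I$ of the $R_I$. Fix such a formal type, of the same rank $n\ge1$, at each $x\in P$.

For each $I$ choose $\xi_{I,1},\dots,\xi_{I,\ell_I}\in\mathbb C^*$ with $\prod_j(A_I-\xi_{I,j})=0$. If $\xi_{I,j}$ is the $c$-th occurrence of $\xi$ in this list, let $\beta_{I,j}$ be the number of Jordan blocks of $A_I$ with eigenvalue $\xi$ and size at least $c$.

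For an integer vector $\gamma=(\gamma_{I,j})$ put $n_I(\gamma)=\sum_j\gamma_{I,j}$. Let $\Lambda$ be the lattice of vectors for which $n(\gamma)=\sum_{I\text{ at }x}r_In_I(\gamma)$ is independent of $x$. Thus $\beta\in\Lambda$. Define

$$\gamma\cdot\gamma'=(2g-2+|P|)\,n(\gamma)n(\gamma')+\sum_x\sum_{I,I'\text{ at }x}i(I,I')\,n_I(\gamma)n_{I'}(\gamma')-\sum_{I,j}\gamma_{I,j}\gamma'_{I,j}.\tag{1}$$

Here $i(I,I')$ is the sum of the pole orders in $z$ of $q-q'$, over all conjugates $q$ of $q_I$ and $q'$ of $q_{I'}$. Put

$$p(\gamma)=1+\tfrac12\gamma^2,\qquad \det(\gamma)=\prod_{I,j}\big((-1)^{r_I-1}\xi_{I,j}\big)^{\gamma_{I,j}}.$$

**Roots for $g\ge1$.** A *real root* has one entry $1$ and one entry $-1$, belonging to the same $I$, and all other entries zero. A *positive imaginary root* is a nonzero element of $\Lambda$ with nonnegative entries.

**Roots for $g=0$.** Formula (2) below embeds $\Lambda$ isometrically in a lattice with orthogonal basis $h,e_1,\dots,e_N$, where $h^2=1$ and $e_i^2=-1$. The embedding depends only on the exponential factors and the $\ell_I$. Let $W$ be generated by the permutations of the $e_i$ and the reflection in $h-e_1-e_2-e_3$. This is the Weyl group of $E_N$. Call $dh-\sum m_ie_i$ *standard* if

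$$m_1\ge\dots\ge m_N\ge0,\qquad d\ge m_1+m_2+m_3.$$

The *real roots* are the elements of $\Lambda\cap W(e_1-e_2)$. The *positive imaginary roots* are the nonzero elements of $\Lambda$ that are $W$-equivalent to a standard vector.

In every genus, $R^+$ consists of the positive imaginary roots and those real roots whose *tail sums* $\sum_{k\ge j}\gamma_{I,k}$ are all nonnegative. For a subgroup $G\subset\Lambda$, let $\Sigma(G)$ be the set of $\gamma\in R^+\cap G$ such that

$$p(\gamma)>p(\gamma_1)+\dots+p(\gamma_k)$$

whenever $\gamma=\gamma_1+\dots+\gamma_k$ with $k\ge2$ and all $\gamma_i\in R^+\cap G$.

**Theorem A.** *An irreducible algebraic connection on $X\setminus P$ with the given formal types exists if and only if $\beta\in\Sigma(\ker\det)$.*

Call a formal type *scalar* if it is $L_x^{\oplus n}$ with $L_x$ of rank one.

**Corollary B.** *For $g\ge1$, an irreducible connection exists if and only if $\det(\beta)=1$ and neither of the following holds. Here $\zeta$ is the product of the formal monodromies of the $L_x$.*

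1. *$g=1$, all types are scalar, and $\zeta$ has order less than $n$.*
2. *$g=1$, $\zeta=1$, and all types are scalar except one, which is $L_x$ tensored with a regular connection with unipotent monodromy of Jordan type $(2,1^{n-2})$.*

**Corollary C.** *Let $g=0$, with one unramified pole and any number of further regular singularities. Then $R^+$ is the set of positive Kac–Moody roots of the graph of Boalch and Hiroe–Yamakawa, recalled in §7. In particular, Boalch's conjectured criterion holds for the wild character varieties attached to supernova graphs.*

The result for Higgs bundles is Theorem D in §6.

### Method

Kostov [Ko] compares the dimension of the reducible tuples with that of all tuples. The difference is $\dim\operatorname{Ext}^1-1$, so obstructions can occur only when $\operatorname{Ext}^1$ is very small. He also transfers solutions from an additive problem by a transcendental correspondence.

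We use nonabelian Hodge theory to pass to Higgs bundles, as in [Si2, Sh, JY]. In one step, inequality (5), we make a dimension count like Kostov's on spectral curves, where it reads

$$p(\gamma+\gamma')-p(\gamma)-p(\gamma')=\gamma\cdot\gamma'-1.$$

The ambient family is now a projective space. Its irreducibility lets dimension counts prove nonexistence as well as existence. Spectral curves on blown-up ruled surfaces have been used by Kontsevich–Soibelman and in [R1, Sz, DDP, LL].

## 2. The surface

Let $Y$ be the total space of $K_X(P)$, completed by a section $\sigma$ at infinity. Let $\sigma_0$ be the zero section, $f$ the fibre class, $\lambda$ the tautological one-form, and $\omega=d\lambda$. The divisor of $\omega$ is $-2\sigma$ minus the fibres over $P$.

For a factor $I$ at $x$, write $r=r_I$ and define

$$\Phi_I(t,y)=\Big(z=t^r,\ \lambda=dq_I+y\,\frac{dt}{t}\Big).$$

Then $\Phi_I^*\omega=dy\wedge dt/t$.

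Order of vanishing along $t=0$ induces a divisorial valuation on $\mathbb C(Y)$. Its extensions after adjoining roots of $z$ correspond to the conjugates of $q_I$. Hence the valuation determines $I$. It has $r$ distinct extensions after adjoining $t$, so $\Phi_I$ has ramification index and residue degree 1 along $t=0$.

Blow up the centres of these valuations until each centre is a curve $D_I$. Call the resulting surface $S_0$.

**Lemma 1.** *The divisor $D_0=-\operatorname{div}\omega$ on $S_0$ is effective, and its support is the union of $\sigma$ and the fibres over $P$. The map $\Phi_I$ extends to a local biholomorphism along $\{t=0\}$. It identifies this line with an open subset of $D_I$ consisting of smooth points of $D_0$.*

*Proof.* By the preceding remarks, $\Phi_I$ is a local biholomorphism at a general point of the line, and maps the line birationally to $D_I$. Translation by $(c/r)\,dz/z$ preserves all our valuations at $x$, so it acts on $S_0$ over a neighbourhood of $x$. In the chart it is $y\mapsto y+c$. This proves the assertions on $\Phi_I$ at every point of the line. In particular, $\omega$ has a simple pole along $D_I$.

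Blowing up a point of multiplicity $\mu$ of the polar divisor creates a pole of order $\mu-1$. If $\mu\le1$, no divisor above that point is a pole. Every point that we blow up lies below some $D_I$. Inductively, therefore, $\mu\ge2$ at every step. ∎

Now fix complex numbers $\alpha_{I,j}$. For $j=1,\dots,\ell_I$ in turn, blow up the point $y=\alpha_{I,j}$ of the strict transform of $D_I$. This gives $b:S\to S_0$, with total exceptional divisors $e_{I,j}$. We call the points $\Phi_I(0,\alpha_{I,j})\in S_0$ *sites*.

The divisor $D=-\operatorname{div}\omega$ on $S$ is connected and maps isomorphically to $D_0$. Put $U=S\setminus D$ and $K=K_S=-D$. A *curve in $U$* means a nonzero effective divisor on $S$ disjoint from $D$. A *$(-2)$-curve* means a smooth rational curve in $U$. By adjunction, an integral curve of negative square is a component of $D$, a $(-1)$-curve or a $(-2)$-curve.

The unimodular lattice $\mathrm{NS}(S)=H^2(S,\mathbb Z)$ is generated by the components of $D$ and the $e_{I,j}$. The only relations say that the fibres over $P$ have the same class. Modulo components of $D$, the fibre over $x$ is $\sum_{I\text{ at }x}r_I\sum_je_{I,j}$. Hence the rule $\gamma_{I,j}=\gamma\cdot e_{I,j}$ identifies $\Lambda$ with the orthogonal complement of the components of $D$.

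To make this explicit, let $k_I$ be the pole order of $q_I$ in $t$. Let $o$ run over the centres blown up in $S_0\to Y$, with total exceptional classes $e_o$. Let $\mu_o(I)$ be the multiplicity at $o$ of an arc $t\mapsto\Phi_I(t,c)$. On $S_0$ this arc is transverse to $D_I$, and on $Y$ it meets $\sigma$ with multiplicity $k_I$. Therefore

$$\gamma=n(\gamma)\sigma_0+\sum_In_I(\gamma)\Big(k_If-\sum_o\mu_o(I)e_o\Big)-\sum_{I,j}\gamma_{I,j}e_{I,j}.\tag{2}$$

For $I,I'$ at the same point, choose such arcs disjoint on $S_0$. Compute their intersection number on $Y$ by Noether's formula, and also by Puiseux expansions in the reciprocal fibre coordinate. This gives

$$\sum_o\mu_o(I)\mu_o(I')=r_Ik_{I'}+r_{I'}k_I-i(I,I').$$

Both sides vanish if one factor is zero. Since $\sigma_0^2=2g-2+|P|$, the intersection form on $\Lambda$ is (1).

If $g=0$, put $h=\sigma_0-\frac{|P|-3}{2}f$ and $e_1=h-f$, and list the $e_o$ and $e_{I,j}$ as $e_2,\dots,e_N$. Then $N\ge4$ and $K=-3h+\sum e_i$. This completes the definition of the roots. It does not involve the $\alpha_{I,j}$.

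## 3. Linear systems

Put $\operatorname{res}\gamma=\sum\alpha_{I,j}\gamma_{I,j}$ and $\Lambda_0=\ker(\operatorname{res})\subset\Lambda$. For $\gamma\in\Lambda$, let $L_\gamma$ be the unique line bundle of class $\gamma$ that is trivial on $\sigma$. Write $|\gamma|$ for its linear system. Every curve in $U$ of class $\gamma$ belongs to $|\gamma|$.

**Lemma 2.** *Classes of curves in $U$ lie in $\Lambda_0$. If $\gamma\in\Lambda_0$, then $L_\gamma|_D$ is trivial. If moreover $|-\gamma|$ is empty, then $h^0(L_\gamma)\ge p(\gamma)+1$.*

*Proof.* Near a site,

$$\lambda=dq_I+\alpha\,\frac{dt}t+(y-\alpha)\frac{dt}t.$$

The last term is holomorphic on $U$, since $y-\alpha$ vanishes on all exceptional curves over the site. For each site, subtract $d(\rho q_I)$ from $\lambda$, where $\rho$ is a cut-off function equal to 1 near the site. The Poincaré–Lelong formula then gives

$$[\omega]=-2\pi i\sum\alpha_{I,j}[e_{I,j}]\quad\text{in }H^2(U,\mathbb C).$$

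Any $\gamma\in\Lambda$ lifts to a class $\tilde\gamma\in H^2_c(U,\mathbb Z)$, and $\int\omega\wedge\tilde\gamma=-2\pi i\operatorname{res}\gamma$. Since $\omega$ vanishes on curves, the first assertion follows.

Let $\mathcal G=\ker(\mathcal O_S^*\to\mathcal O_D^*)$. The exponential $\mathcal O_S(-D)\to\mathcal G$ is surjective, and its kernel is $\mathbb Z_U$ extended by zero. We obtain an exact sequence

$$H^1(S,\mathcal G)\to H^2_c(U,\mathbb Z)\to H^2(S,K)=\mathbb C.$$

Up to a nonzero constant, the last map is integration against $\omega$. So if $\operatorname{res}\gamma=0$, some line bundle of class $\gamma$ is trivial on $D$. It must be $L_\gamma$.

The map $H^1(\mathcal O_S)\to H^1(\mathcal O_D)$ is injective because $\sigma\subset D$. The sequence $0\to K\to\mathcal O_S\to\mathcal O_D\to0$ therefore gives

$$h^0(\mathcal O_D)=h^1(\mathcal O_D)=g+1.$$

If $|-\gamma|$ is empty, then $H^2(L_\gamma)=H^2(K\otimes L_\gamma)=0$, and $H^1(L_\gamma)$ surjects onto $H^1(\mathcal O_D)$. Riemann–Roch yields $h^0(L_\gamma)\ge(1-g+\gamma^2/2)+(g+1)$. ∎

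For $g=0$ the next lemma is due to Harbourne [Ha]. The argument follows Saint-Donat's for K3 surfaces.

**Lemma 3.** *Let $0\ne\gamma\in\Lambda_0$ be nef. Then a general member of $|\gamma|$ is a curve in $U$, and one of the following holds.*

1. *$\gamma^2>0$, $\dim|\gamma|=p(\gamma)$, and a general member is integral.*
2. *$\gamma=k\delta$, where $\delta$ is the fibre class of a genus one fibration $S\to\mathbb P^1$ contracting $D$. The members are the sums of $k$ fibres.*
3. *$\gamma=k\delta+C$, with $\delta$ as in case 2, $k\ge2$, and $C$ a $(-2)$-curve with $\delta\cdot C=1$. Here $|\gamma|=|k\delta|+C$ has dimension $k=p(\gamma)$.*

*Proof.* By Lemma 2, $\dim|\gamma|\ge1$. Write $\gamma=M+Z$, with $M$ the moving part and $Z$ the fixed part.

We first note what happens if $M\in\Lambda$ and $M^2=0$. Then $M$ is base-point free, and its class is a multiple $k\delta$ of the fibre class of a fibration with connected fibres that contracts $D$. The general fibre has genus one by adjunction. Also $\delta\cdot f>0$, since $\delta$ is not proportional to $f$. So the base is $\mathbb P^1$ and $\dim|M|=k$.

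Suppose $\gamma^2=0$. Then $\gamma\cdot M=0$, so $M$ is proportional to $\gamma$ by the Hodge index theorem. Hence $M=k\delta$, $Z\in\Lambda_0$ and $Z^2=0$. A nonzero $Z$ would move by Lemma 2. Thus $Z=0$, which is case 2.

Suppose $\gamma^2>0$. Kawamata–Viehweg vanishing gives $H^1(K\otimes L_\gamma)=0$. A trivializing section on $D$ therefore lifts, so a general member lies in $U$. Moreover,

$$h^0(L_\gamma)=\chi(K\otimes L_\gamma)+g+1=p(\gamma)+1.$$

We use the following fact:

$(*)$ If $\gamma=M'+Z'$ with $M'$ nef, $Z'$ effective and $M'^2=\gamma^2$, then $Z'=0$.

Indeed, $(\gamma+M')\cdot Z'=0$ forces $\gamma\cdot Z'=Z'^2=0$, and the index theorem applies.

If $M^2>0$, then $p(M)=\dim|M|=p(\gamma)$, so $Z=0$ by $(*)$. By Bertini, a general member is integral unless it consists of $k\ge2$ members of a pencil. These would have positive even square, giving $k\ge\dim|M|=p(M)\ge1+k^2$. This is impossible, so we are in case 1.

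If $M^2=0$, then $M=k\delta$ with $k=p(\gamma)\ge2$. From $2k-2=\gamma^2\ge k\,\delta\cdot\gamma>0$ we get $\delta\cdot Z=1$. So $Z$ contains a section $C$ of the fibration, which is a $(-2)$-curve. The class $k\delta+C$ is nef of square $2k-2$, and equals $\gamma$ by $(*)$. ∎

## 4. Roots

For a class $C$ of square $-2$, put $s_Cv=v+(v\cdot C)C$. Let $W_0$ be generated by the reflections in the $(-2)$-curves. Fix an ample class $H$, and let

$$\mathcal C=\{v:v^2\ge0,\ v\cdot H\ge0\}.$$

All these reflections preserve $\mathcal C$. Put $\mathcal E=We_N$ if $g=0$, and $\mathcal E=\{e_{I,j}\}$ if $g\ge1$.

**Lemma 4.** *The classes in $\mathcal E$ are effective and include every $(-1)$-curve not contained in $D$. Every $(-2)$-curve is a real root, and $W_0$ preserves $\mathcal E$. The positive imaginary roots are the nonzero classes in $\Lambda\cap\mathcal C$ that are nonnegative on $\mathcal E$.*

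*Proof.* Let $g\ge1$. Rational curves lie in fibres. So the $(-1)$-curves in question are among the $e_{I,j}$, and the $(-2)$-curves are the classes $e_{I,j}-e_{I,k}$ for consecutive indices $j<k$ at one site. A nonzero vector with nonnegative entries has $\gamma^2\ge0$ by (1), and $\gamma\cdot f>0$. This proves the lemma for $g\ge1$.

Let $g=0$. We use the classical method of Noether and Nagata. The standard vectors and $e_N$ are nonnegative on the simple roots $h-e_1-e_2-e_3$ and $e_i-e_{i+1}$. For two such vectors $v,v'$,

$$wv\cdot v'\ge v\cdot v'\qquad(w\in W),\tag{3}$$

because $wv-v$ is a nonnegative combination of simple roots. The class $f=h-e_1$ is standard, so $E\cdot f\ge0$ for $E\in\mathcal E$. Hence $h^2(E)=0$, and $E$ is effective because $\chi(E)=1$.

A standard vector $v$ with $K\cdot v\le0$ satisfies $\sum_{i\ge4}m_i^2\le m_3(3d-m_1-m_2-m_3)$. Therefore

$$v^2\ge\sum_{i\le3}(d-m_i)(m_i-m_3)\ge0.\tag{4}$$

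By (3) and (4), positive imaginary roots lie in $\mathcal C$ and are nonnegative on $\mathcal E$. Conversely, for a nonzero class with these properties, a $W$-translate with minimal $d$ and decreasing $m_i$ is standard.

Finally, let $C$ be a $(-1)$- or $(-2)$-curve. Neither $K+C$ nor $K-C$ is effective. Choose $v=\pm wC=dh-\sum m_ie_i$ with $d\ge0$ minimal and the $m_i$ decreasing. If $d=0$, then $wC$ is some $e_i$ or $e_i-e_j$, as required.

Suppose $d>0$. By minimality, $m_1+m_2+m_3$ is at most $d$ or at least $3d$. Since $\sum m_i^2\le d^2+2$, the second alternative forces $v=h-e_1-e_2-e_3$. This vector is conjugate to $e_1-e_2$, contradicting minimality. So $m_1+m_2+m_3\le d$. Since $\sum m_i\ge3d-1>d$, we have $m_3\ge0$. Replacing the negative $m_i$ by zero thus gives a standard vector $v_+$.

We claim that $v_+^2+K\cdot v_+\ge0$. We have $v^2+K\cdot v\ge-2$, and each replacement adds $m_i^2-m_i\ge2$. If there is no replacement, (4) forces $K\cdot v=1$ and $v^2=-1$. This proves the claim.

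In particular $v_+\ne df$, so $v_+\cdot f=d-m_1>0$. By (3), $w^{-1}v_+\cdot f>0$. Riemann–Roch now shows that $K+w^{-1}v_+$ is effective. Adding classes from $\mathcal E$ shows that $K\pm C$ is effective, a contradiction. ∎

**Proposition 5.**

1. *The positive imaginary roots in $\Lambda_0$ are the $W_0$-translates of the nonzero nef classes in $\Lambda_0$.*
2. *The real roots in $\Lambda_0$ are the $W_0$-translates of the $(-2)$-curves.*
3. *Every element of $R^+\cap\Lambda_0$ is the class of a curve in $U$. For each $(-2)$-curve $C$, the reflection $s_C$ permutes $(R^+\cap\Lambda_0)\setminus\{C\}$.*

*Proof.* Let $0\ne v\in\mathcal C$ be an integral class that is nonnegative on $\mathcal E$ and on the components of $D$. If $v$ is not nef, it is negative on a $(-2)$-curve $C$. Replacing $v$ by $s_Cv$ preserves the hypotheses and lowers the positive integer $v\cdot H$. Finitely many steps therefore make $v$ nef.

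With Lemma 4 this proves part 1. It also writes each positive imaginary root in $\Lambda_0$ as a nef class plus $(-2)$-curves. By Lemma 3, such a root is the class of a curve in $U$.

By Lemma 2, for a real root $\gamma\in\Lambda_0$ exactly one of $\pm\gamma$ is effective. Furthermore:

$(\dagger)$ If $\gamma$ and $-s_C\gamma$ are both effective, then $\gamma=C$.

Indeed, their sum is a multiple of $C$, whose linear system has only one member.

Part 2 is clear for $g\ge1$. For $g=0$, take $\gamma$ effective and apply the first paragraph to $v=s_\gamma H$. We obtain $w\in W_0$ with $wv$ nef. Since $w\gamma\cdot wv=-\gamma\cdot H<0$, the root $w\gamma$ is not effective. Write $w$ as a product of generating reflections, and apply $(\dagger)$ at the first change of sign. This proves part 2.

Any finite set of $(-2)$-curves defines a symmetric generalized Cartan matrix, whose real roots are positive or negative [Kac]. Hence a real root in $\Lambda_0$ is, up to sign, a sum of $(-2)$-curves.

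An integral curve in $U$ has nonnegative tail sums. Indeed, either all its entries are nonnegative, or it is contracted by $b$ and equals $e_{I,j}-e_{I,k}$ with $j<k$. So the sign is positive exactly for the roots in $R^+$. Part 3 now follows from $(\dagger)$. ∎

## 5. Stable sheaves

Fix $B\in\mathrm{NS}(S)\otimes\mathbb R$. For a coherent sheaf or bounded complex $F$ on $S$ supported in $U$, put

$$\deg F=\chi(F)+B\cdot c_1(F).$$

Call a nonzero sheaf $F$ *$B$-stable* if $\deg F=0$ and every nonzero proper subsheaf has negative degree. Such sheaves are pure of dimension one, and nonzero maps between them are isomorphisms.

Since $\omega$ trivializes $K$ on $U$, sheaves supported in $U$ satisfy

$$\operatorname{Ext}^i(F,F')^\vee=\operatorname{Ext}^{2-i}(F',F),\qquad\chi(F,F')=-c_1(F)\cdot c_1(F').$$

Let $G_B=\{\gamma\in\Lambda_0:B\cdot\gamma\in\mathbb Z\}$.

**Theorem 6.** *A $B$-stable sheaf with first Chern class $\gamma$ exists if and only if $\gamma\in\Sigma(G_B)$.*

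The proof needs two lemmas.

**Lemma 7.** *Let $C$ be a $(-2)$-curve with $B\cdot C\notin\mathbb Z$. A $B$-stable sheaf of class $\gamma$ exists if and only if an $s_CB$-stable sheaf of class $s_C\gamma$ exists.*

*Proof.* By symmetry, one direction suffices. Tensoring with line bundles changes $B$ by arbitrary integral classes. Since $C$ is primitive in a unimodular lattice, we may assume $0<B\cdot C<1$. Then $\mathcal O_C(k)$ has positive degree for $k\ge-1$ and negative degree otherwise.

Put $A=\mathcal O_C(-1)$. The spherical twist $T$ in $A$ is an autoequivalence of the derived category [ST], with triangles

$$R\operatorname{Hom}(A,F)\otimes A\to F\to TF,\qquad T^{-1}F\to F\to R\operatorname{Hom}(F,A)^\vee\otimes A.$$

It preserves $\chi$ and acts on $c_1$ by $s_C$.

Let $F$ be $B$-stable. Then $\operatorname{Hom}(A,F)=0$, since nonzero quotients of $A$ have positive degree. The image of $F\to\operatorname{Hom}(F,A)^\vee\otimes A$ is a sum of sheaves $\mathcal O_C(k)$ with $k\le-1$. Each is a quotient of $F$, so $k=-1$. The image is thus a direct summand, and universality shows that the map is surjective. Consequently $F'=T^{-1}F$ is a sheaf.

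Take an exact sequence $0\to N\to F'\to Q\to0$ with $N,Q\ne0$. Applying $T$ gives $H^{-1}(TN)=H^1(TQ)=0$ and an exact sequence of cohomology sheaves

$$0\to H^{-1}(TQ)\to H^0(TN)\xrightarrow{\varphi}F\to H^0(TQ)\to H^1(TN)\to0.$$

Hence the $s_CB$-degree of $N$ is

$$\deg TN=\deg H^{-1}(TQ)+\deg\operatorname{im}\varphi-\deg H^1(TN).$$

The sheaf $H^1(TN)$ is a sum of copies of $A$. The sheaf $H^{-1}(TQ)$ is the kernel of $\operatorname{Hom}(A,Q)\otimes A\to Q$. It receives no nonzero map from $A$, so it is a sum of sheaves $\mathcal O_C(k)$ with $k\le-2$.

All three terms on the right are therefore nonpositive. If all vanish, then $TN=0$ or $TQ=0$, which is impossible. So $F'$ is $s_CB$-stable. ∎

The next lemma combines Mukai's symplectic form with an isotropy argument of the kind Laumon used for the nilpotent cone.

**Lemma 8.** *If $B$-stable sheaves of class $\gamma$ exist, their Fitting supports contain a constructible subset of $|\gamma|$ of dimension at least $p(\gamma)$.*

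*Proof.* Let $F$ be stable and put $p=p(\gamma)$. Its Ext groups with itself have dimensions $1,2p,1$.

For a deformation $F_k$ over $R=\mathbb C[\epsilon]/\epsilon^{k+1}$, the complex $R\operatorname{Hom}(F_k,F_k)$ has a minimal model $R\to R^{2p}\to R$. The first differential vanishes because the identity lifts, and the second vanishes by duality. So the groups $\operatorname{Ext}^1(F_k,F_k)$ surject under reduction. By the $T^1$-lifting theorem [Kaw], the moduli space of simple sheaves is smooth at $F$, of dimension $2p$.

Stability is open. Indeed, a destabilizing quotient $Q$ has effective first Chern class of bounded $H$-degree, and

$$-h^1(F)\le\chi(Q)\le-B\cdot c_1(Q).$$

Thus only finitely many proper relative Quot schemes occur in a given family.

We obtain a smooth variety $V$ of dimension $2p$ carrying a family of stable sheaves with bijective Kodaira–Spencer maps. It suffices to show that the fibres of the support morphism $V\to|\gamma|$ have dimension at most $p$. Let $V'$ be a smooth irreducible locally closed subvariety of a fibre.

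After shrinking $V'$, the family over $V'$ has a finite filtration with flat quotients, each pushed forward from $\tilde Z\times V'$, where $\tilde Z$ is the normalization of a component $Z$ of the fixed support. To construct it, first filter by products of the ideals of the components, so that each quotient is a sheaf on some $Z\times V'$. Treat such a quotient as follows.

* After shrinking $V'$, its torsion splits into a part over the smooth locus of $Z$ and parts over the singular points. Filter the latter by powers of maximal ideals.
* Its torsion-free quotient, multiplied by the conductor, is a module on $\tilde Z\times V'$. The remaining quotient is again supported over the singular points.

Generic flatness completes the construction.

Consider the nondegenerate pairing $\operatorname{tr}(\omega\,\eta\circ\eta')\in H^2(S,K)$ on $\operatorname{Ext}^1(F,F)$, for $F$ in $V'$. Tangent vectors to $V'$ define filtered extensions, and multiplication by $\omega$ preserves the filtration. The trace of a filtered morphism is the sum of the traces on the graded pieces [Il, V.3.7]. On each piece, the product $\eta\circ\eta'$ comes from an $\operatorname{Ext}^2$ group on a smooth curve, so it vanishes. The tangent spaces of $V'$ are therefore isotropic, and $\dim V'\le p$. ∎

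*Proof of Theorem 6.* Either condition implies that $\gamma$ is the class of a curve in $U$. We use induction on $H\cdot\gamma$, for all $B$ at once.

Suppose first that $\gamma$ is not nef. Then $\gamma\cdot C<0$ for some $(-2)$-curve $C$.

If $B\cdot C\notin\mathbb Z$, Proposition 5 shows that $s_C$ maps $R^+\cap G_B$ bijectively to $R^+\cap G_{s_CB}$. Lemma 7 and induction finish this case.

If $B\cdot C\in\mathbb Z$, we show that both conditions are equivalent to $\gamma=C$. Some $A=\mathcal O_C(k)$ is $B$-stable. If $F$ is stable of class $\gamma$, then $\chi(A,F)>0$. There is thus a nonzero map between $A$ and $F$ in one direction, so $F\cong A$. On the other side, $C\in\Sigma(G_B)$, since $C$ is not a sum of two curve classes. If $\gamma\ne C$ lies in $R^+\cap G_B$, the decomposition

$$\gamma=s_C\gamma+C+\dots+C$$

violates the strict inequality.

Now suppose that $\gamma$ is nef, so that $\gamma\in R^+$. We may assume $B\cdot\gamma\in\mathbb Z$, since both conditions require it. We follow the cases of Lemma 3.

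In cases 1 and 3, a decomposition $\gamma=\sum\gamma_i$ in $R^+\cap G_B$ gives a finite addition map $\prod|\gamma_i|\to|\gamma|$. By Lemma 2,

$$\sum p(\gamma_i)\le\sum\dim|\gamma_i|\le\dim|\gamma|=p(\gamma).\tag{5}$$

Equality throughout forces the addition map to be surjective.

*Case 1.* A general member is integral, so equality in (5) is impossible and $\gamma\in\Sigma(G_B)$. A line bundle of Euler characteristic $-B\cdot\gamma$ on a general member is $B$-stable.

*Case 2: $\gamma=k\delta$.* We show that both conditions say that $B\cdot\delta$ has order exactly $k$ in $\mathbb R/\mathbb Z$.

A stable sheaf has connected support, so it is supported on one fibre. If one exists, Lemma 8 provides one on a smooth fibre. A local coordinate on the base acts on it by a scalar. It is therefore a stable vector bundle on that elliptic curve, of rank $k$ and ordinary degree $-kB\cdot\delta$. By Atiyah [At], such bundles exist exactly when these two integers are coprime. This is the stated condition.

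If the order is $k'<k$, then $\gamma=k'\delta+(k-k')\delta$ violates the inequality. Suppose the order is $k$. Every summand $\gamma_i$ of a decomposition is orthogonal to $\delta$. By the index theorem and Lemma 3, either $p(\gamma_i)=0$ or $\gamma_i=j\delta$ for an integer $0<j<k$. The latter class is not in $G_B$. So $\sum p(\gamma_i)=0<p(\gamma)$.

*Case 3: $\gamma=k\delta+C$.* We show that both conditions say $B\cdot\delta\notin\mathbb Z$. A general member of $|\gamma|$ is a nodal curve $Z=C+E_1+\dots+E_k$, with distinct smooth fibres $E_i$.

Equality in (5) forces some $\gamma_i$ to be $j\delta$, with $j=\dim|j\delta|=p(j\delta)=1$. Then $B\cdot\delta\in\mathbb Z$. Conversely, if $B\cdot\delta\in\mathbb Z$, the decomposition $\gamma=\delta+\dots+\delta+C$ gives equality.

If a stable sheaf exists, Lemma 8 provides one, $F$, with Fitting support such a curve $Z$. Let $F_1$ and $F_2$ be its maximal subsheaves supported on $E_1$ and on $Z-E_1$. These curves meet in a single node and $F$ has rank one, so $F/(F_1\oplus F_2)$ has length at most one. Thus $\deg F_1+\deg F_2\ge-1$. If $B\cdot\delta$ were an integer, both degrees would be negative integers, a contradiction.

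If $B\cdot\delta\notin\mathbb Z$, choose a line bundle $F$ on $Z$ with $0<\deg(F|_{E_i})<1$ for all $i$. Choose its restriction to $C$ so that $\deg F=0$. Saturated subsheaves correspond to subcurves. For a subcurve omitting $C$, the subsheaf is a sum of sheaves of degrees $\deg(F|_{E_i})-1<0$. For a proper subcurve containing $C$, the quotient is a sum of sheaves $F|_{E_i}$ and has positive degree. So $F$ is stable. ∎

## 6. Higgs bundles and connections

A *good filtered Higgs bundle* with our exponential factors consists of:

* a vector bundle $V$ on $X$, with a meromorphic Higgs field $\theta$ whose poles lie in $P$;
* decompositions $\hat V_x=\bigoplus_IV_I$, where $V_I$ is a free $\mathbb C[[t]]$-module on which $\theta=dq_I+y\,dt/t$, with $y\in\operatorname{End}_{\mathbb C[[t]]}V_I$;
* increasing $y$-invariant filtrations of the spaces $V_I/tV_I$, indexed by weights $a\in(-1,0]$.

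This is the notion of [M2], written on the $t$-discs. A weight $a$ in $t$ gives the weights $(a-k)/r_I$ in $z$, for $0\le k<r_I$. So the filtered degree is

$$\deg V-\sum_{I,a}\Big(a-\frac{r_I-1}{2}\Big)\dim\operatorname{Gr}_aV_I.$$

We call the bundle *stable* if this degree is zero and every nonzero proper invariant subbundle has negative filtered degree.

Prescribe the conjugacy classes of $y$ on all the $\operatorname{Gr}_aV_I$, and encode them as before. For each $I$, list pairs $(a_{I,j},\alpha_{I,j})$ of a weight and an eigenvalue, repeating each pair at least as often as the size of its largest Jordan block. At the $c$-th occurrence of a pair, let $\beta_{I,j}$ count its blocks of size at least $c$.

**Theorem D.** *A stable good filtered Higgs bundle with these local data exists if and only if $\beta\in\Sigma(G)$, where*

$$G=\Big\{\gamma\in\Lambda:\ \sum\alpha_{I,j}\gamma_{I,j}=0,\quad\sum\Big(a_{I,j}-\frac{r_I-1}2\Big)\gamma_{I,j}\in\mathbb Z\Big\}.$$

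*Proof.* The criterion does not depend on the order of the lists. Indeed, exchanging adjacent distinct pairs acts by reflection in $\varepsilon=e_{I,j}-e_{I,j+1}$, and $\varepsilon\notin G$. This reflection permutes $R^+\setminus\{\varepsilon\}$, by Proposition 5 applied with all residues zero. We may therefore assume that the weights in each list are nonincreasing.

Construct $S$ from the $\alpha_{I,j}$, and put

$$B=-f-\sum\Big(a_{I,j}-\frac{r_I-1}2\Big)e_{I,j}.$$

Then $G=G_B$. By Theorem 6, it suffices to compare the required Higgs bundles with $B$-stable sheaves of class $\beta$.

**Step 1: an equivalence of categories.** We use the following result of Van den Bergh [VdB, §3]. It applies to $b$, whose fibres have dimension at most one and which satisfies $Rb_*\mathcal O=\mathcal O$.

The sheaves with $R^1b_*=0$ form the torsion class of a torsion pair $(\mathcal T,\mathcal F)$, and $b_*$ vanishes on $\mathcal F$. Let $\mathrm{Per}$ be the abelian category of complexes with $H^0\in\mathcal T$, $H^{-1}\in\mathcal F$ and no other cohomology. Let $\mathcal L$ be a relatively globally generated vector bundle with a summand $\mathcal O$, relatively ample determinant, and $R^1b_*\mathcal L^\vee=0$. Then $F\mapsto Rb_*(F\otimes\mathcal L)$ is an equivalence from $\mathrm{Per}$ to coherent $b_*\mathcal End(\mathcal L)$-modules.

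At a site, renumber its indices as $1,\dots,\ell$, and replace $y$ by $y-\alpha$. Put $L_j=\mathcal O(-e_1-\dots-e_j)$ and $L_0=\mathcal O$. Near the site, $L_j$ is generated by the ideal $(t,y^j)$. Its dual is the pullback of the relative canonical bundle of the first $j$ blow-ups, so it has no $R^1b_*$. It has degree one on the $j$-th exceptional component and degree zero on the others. We may thus take $\mathcal L$ to be the sum of $\mathcal O$ and these bundles over all sites.

On the $k$-th exceptional component, $t$ and $y$ vanish to orders $k$ and $1$. Hence $b_*\mathcal Hom(L_i,L_j)$ is $\mathcal O$ for $j\le i$, and is $(t,y^{j-i})$ for $j>i$. Write $M_j=Rb_*(F\otimes L_j)$ for the components of the module attached to $F$.

Let $\mathcal P\subset\mathrm{Per}$ be the abelian subcategory of objects supported in $U$. Near the site, the map $t:L_0\to L_\ell$ has zero divisor $D$, on which $b$ is an isomorphism. So $F\in\mathcal P$ exactly when the support of $M_0$ meets $D_0$ only in sites and each $t:M_0\to M_\ell$ is an isomorphism.

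In particular, the objects of $\mathcal P$ with no zero-dimensional submodule are the pure one-dimensional sheaves $M_0$ with such support, together with chains

$$M_0\supset M_1\supset\dots\supset M_\ell=tM_0,\qquad yM_{j-1}\subset M_j\tag{6}$$

near the sites. For these objects, $c_1(F)\cdot e_j=\dim M_{j-1}/M_j$.

**Step 2: stability.** Consider an object of $\mathcal P$ whose module is supported at a site, and let $l_j$ be the length of $M_j$. Then $l_\ell=l_0$, and the degree is

$$(1-a_1+a_\ell)\,l_0+\sum_{j=1}^{\ell-1}(a_j-a_{j+1})\,l_j.\tag{7}$$

This is nonnegative, and positive if $l_0>0$. Away from the sites, the degree of a zero-dimensional module is its length.

A nonzero $N\in\mathcal F$ supported in $U$ has $R^1b_*N\ne0$. Applying (7) to $N[1]$ gives $\deg N<0$.

Define stability in $\mathcal P$ by the same degree conditions as for sheaves. We claim that its stable objects are exactly the $B$-stable sheaves.

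A $B$-stable sheaf $F$ has no nonzero quotient in $\mathcal F$, so it lies in $\mathcal T$. A subobject of $F$ in $\mathcal P$ is a sheaf mapping to $F$ with kernel in $\mathcal F$. Its degree is negative unless it is $0$ or $F$.

Conversely, let $F$ be stable in $\mathcal P$. The subobject $H^{-1}(F)[1]$ must vanish, since otherwise it has positive degree. So $F$ is a sheaf. Any subsheaf has a torsion part in $\mathcal T$, which is a subobject of $F$ in $\mathcal P$, and a quotient in $\mathcal F$. Thus nonzero proper subsheaves have negative degree. This proves the claim.

By (7), a stable object of class $\beta$ has no zero-dimensional submodule. It therefore has the form (6).

**Step 3: spectral sheaves.** The support of a sheaf $M_0$ as in (6) is finite over $X$. Its direct image is a vector bundle $V$, with Higgs field given by multiplication by $\lambda$. By Lemma 1, the completions of $M_0$ at the sites on $D_I$ add up to a summand $V_I$ of the required form. Give the step $M_{j-1}/M_j$ the weight $a_j$.

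Conversely, given a good filtered Higgs bundle, split each $V_I$ according to the eigenvalues of $y$ modulo $t$, by Hensel's lemma. The summands are modules over the completed local rings of the sites. They extend the usual spectral sheaf on $T^*(X\setminus P)$ to a pure sheaf $M_0$.

Thus objects (6) are good filtered Higgs bundles equipped with a flag in each generalized eigenspace of each graded piece, such that the nilpotent part of the residue lowers the flag. Invariant subbundles correspond to saturated subobjects. Since $\deg V=\chi(M_0)-\operatorname{rank}V$, our choice of $B$ makes the two notions of degree agree.

Let $i,\dots,k$ be a maximal block of indices at a site with equal weights. Consider the subobject $M^\circ\subset M$ defined on every such block by

$$M^\circ_{i-1+c}=y^cM_{i-1}+M_k\qquad(0\le c\le k-i+1).$$

It is the smallest subobject that agrees with $M$ away from the sites and at the ends of all blocks. By (7), $\deg M^\circ=\deg M$.

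If $M$ is stable of class $\beta$, then its Higgs bundle is stable and $M=M^\circ$. The flags are therefore the images of the powers of the nilpotent parts. This says exactly that the Jordan blocks are those prescribed by $\beta$.

Conversely, equip a stable Higgs bundle having the prescribed data with these flags. The resulting object $M=M^\circ$ has class $\beta$. A nonzero subobject of smaller rank has degree at most that of its saturation, by (7), hence negative degree. A subobject of full rank has degree at most zero. If equality holds, (7) shows that it contains $M^\circ=M$. So $M$ is stable. ∎

### Proof of Theorem A

Write each $\xi\in\mathbb C^*$ uniquely as

$$\xi=e^{2\pi i(a-\alpha)},\qquad a\in(-1,0],\quad\alpha\in i\mathbb R.$$

We use the wild nonabelian Hodge correspondence in the following form.

> An irreducible connection with the given formal types exists if and only if there is a stable good filtered Higgs bundle with the same exponential factors and the following residues. The Jordan blocks of $y$ on $\operatorname{Gr}_aV_I$ with eigenvalue $\alpha\in i\mathbb R$ have the same sizes as those of $A_I$ with eigenvalue $e^{2\pi i(a-\alpha)}$, and there are no other eigenvalues.

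This is due to Simpson [Si1] in the tame case, and to Sabbah, Biquard–Boalch [BB] and Mochizuki in the wild case. The global equivalence, including ramification, is [M2, Theorem 1.1]. We apply it to the Deligne–Malgrange filtration. For this filtration every subconnection has degree zero, so stability means irreducibility.

The local comparison is Simpson's table, extended to wild harmonic bundles in [M1, Chapters 7, 8 and 11]. We have multiplied the Higgs field by 2. On a ramified local cover, the reduction to a tame harmonic bundle for each exponential factor is functorial. It therefore descends to the $t$-discs used above.

With the lists $(a_{I,j},\alpha_{I,j})$ obtained from the $\xi_{I,j}$, we have

$$\det(\gamma)=\exp2\pi i\Big(\sum\Big(a_{I,j}-\frac{r_I-1}2\Big)\gamma_{I,j}-\sum\alpha_{I,j}\gamma_{I,j}\Big).$$

The first sum is real and the second is purely imaginary. Hence $\ker\det=G$, and Theorem A follows from Theorem D. ∎

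## 7. The corollaries

*Proof of Corollary B.* Assume $\det(\beta)=1$, which is necessary. Order each list so that the $\beta_{I,j}$ are nonincreasing. Define $S$ and $B$ by the formulas of §6, so that $G_B=\ker\det$. The positive imaginary root $\beta$ is nonnegative on all $(-2)$-curves, so it is nef.

By the proof of Theorem 6, the criterion fails in exactly two situations:

* $\beta=k\delta$, and $\det(\delta)$ has order less than $k$;
* $\beta=k\delta+C$, and $\det(\delta)=\det(C)=1$.

Here $\delta$ has nonnegative entries and square zero. Formula (1) forces $g=1$. It also forces $\delta$ to have a single nonzero entry at each point of $P$, belonging to an unramified factor. So $\delta$ is a multiple of a class of rank one. Applying Lemma 3 to that class shows that $\delta$ itself has rank one. Thus $k=n$ and $\det(\delta)=\zeta$.

The first situation is exception 1. In the second, $C=e_{I,j}-e_{I,j'}$ with $\xi_{I,j}=\xi_{I,j'}$, and the corresponding entries of $\beta$ are $n-1$ and $1$. This is exception 2. Conversely, in both exceptions the decompositions given in Cases 2 and 3 of that proof violate the criterion. ∎

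*Proof of Corollary C.* Put the distinguished pole at $\infty$, so that its factors $q_I$ are polynomials on $\mathbb A^1$. The lattice $\Lambda$ has the following basis.

* For each $I$ at $\infty$, take the vector $\varepsilon_I$ with entry 1 at $(I,1)$ and at the first index of each finite pole, and all other entries zero.
* For each factor $I$ at any pole and each $j\ge2$, take $\varepsilon_{I,j}=e_{I,j-1}-e_{I,j}$.

The coordinates in this basis are tail sums. By (1), all basis vectors have square $-2$, and

$$\varepsilon_I\cdot\varepsilon_{I'}=\deg(q_I-q_{I'})-1\qquad(I\ne I').$$

Their intersection graph $\Gamma$ has these edges between the core vertices $\varepsilon_I$, and a leg attached to each core vertex. Each finite pole contributes a leg whose first vertex is joined to every core vertex. This is the graph of [Bo, HY].

Since $R^+$ does not depend on the residues, take all $\alpha_{I,j}=0$. Then $\Lambda_0=\Lambda$, and every basis vector is a $(-2)$-curve. For $\varepsilon_I$, the curve is the closure of the graph of $dq_I$.

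There are no other $(-2)$-curves. Any other would have nonnegative coordinates and nonnegative products with all basis vectors, hence nonnegative square. So $W_0$ is the Weyl group of $\Gamma$.

By Lemma 3, the nonzero nef classes in $\Lambda$ are the nonzero nonnegative combinations of basis vectors that are nonnegative on every basis vector. Their supports in $\Gamma$ are connected. Otherwise two connected parts would be orthogonal nonproportional nef classes, contrary to the index theorem. These classes thus form Kac's fundamental region. Proposition 5 now identifies $R^+$ with the positive roots of $\Gamma$. ∎

## References

[Ar] D. Arinkin, *Rigid irregular connections on $\mathbb P^1$*, Compos. Math. 146 (2010).

[At] M. Atiyah, *Vector bundles over an elliptic curve*, Proc. London Math. Soc. 7 (1957).

[BB] O. Biquard, P. Boalch, *Wild non-abelian Hodge theory on curves*, Compos. Math. 140 (2004).

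[Bo] P. Boalch, *Global Weyl groups and a new theory of multiplicative quiver varieties*, arXiv:1307.1033.

[CBH] W. Crawley-Boevey, A. Hubery, *The Deligne–Simpson problem*, arXiv:2509.11998.

[CBS] W. Crawley-Boevey, P. Shaw, *Multiplicative preprojective algebras, middle convolution and the Deligne–Simpson problem*, Adv. Math. 201 (2006).

[DDP] D.-E. Diaconescu, R. Donagi, T. Pantev, *BPS states, torus links and wild character varieties*, arXiv:1704.07412.

[Ha] B. Harbourne, *Anticanonical rational surfaces*, Trans. Amer. Math. Soc. 349 (1997).

[He] L. Hennecart, *The Deligne–Simpson problem via 2-Calabi–Yau categories*, arXiv:2604.06991.

[Hi] K. Hiroe, *Linear differential equations on the Riemann sphere and representations of quivers*, arXiv:1307.7438.

[HY] K. Hiroe, D. Yamakawa, *Moduli spaces of meromorphic connections and quiver varieties*, arXiv:1305.4092.

[Il] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239.

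[JY] K. Jakob, Z. Yun, *A Deligne–Simpson problem for irregular $G$-connections over $\mathbb P^1$*, arXiv:2301.10967.

[Kac] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge, 1990.

[Kaw] Y. Kawamata, *Unobstructed deformations*, J. Algebraic Geom. 1 (1992).

[Ko] V. P. Kostov, *On the Deligne–Simpson problem and its weak version*, arXiv, October 2003.

[KW] M. Kamgarpour, B. Whitbread, *Counting points on braid varieties and the Deligne–Simpson problem*, arXiv:2603.20499.

[LL] J. C. Lee, S. Lee, *Relative spectral correspondence for parabolic Higgs bundles and Deligne–Simpson problem*, arXiv:2509.08527.

[M1] T. Mochizuki, *Wild harmonic bundles and wild pure twistor $D$-modules*, Astérisque 340 (2011).

[M2] T. Mochizuki, *Good wild harmonic bundles and good filtered Higgs bundles*, SIGMA 17 (2021), 068.

[R1] E. Rains, *The birational geometry of noncommutative surfaces*, arXiv:1907.11301.

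[R2] E. Rains, *The (noncommutative) geometry of difference equations*, arXiv:2504.16187.

[Sh] C. Shu, *The tame Deligne–Simpson problem*, arXiv:2509.11841.

[Si1] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[Si2] C. Simpson, *Products of matrices*, CMS Conf. Proc. 12 (1992).

[ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).

[Sz] S. Szabó, *The birational geometry of irregular Higgs bundles*, arXiv:1502.02003.

[VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
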